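\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Ibf}{\mathbf I}
\newcommand{\Wbf}{\mathbf W}
\newcommand{\Bbf}{\mathbf B}
\newcommand{\Sfrak}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator*{\esssup}{ess\,sup}

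\title[Dimension-free estimates for nodal and singular sets]{Dimension-free estimates for the nodal and singular sets of Schr\"odinger eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ solve a Schr\"odinger equation with bounded potential on the $n$-dimensional flat torus, or the corresponding equation for the Ornstein--Uhlenbeck operator. We prove that the $r$-neighborhoods of the nodal set and of the singular set of $u$ have measure at most $Cr$ and $Cr^2$, where $C$ depends only on the supremum norm of the potential. Thus, on these spaces, the estimates of Hardt--Simon and Naber--Valtorta hold with constants independent of $n$. The method also applies when $n=\infty$. It shows that $\{u>0\}$ has finite perimeter in Wiener space, with no nondegeneracy assumption on $\nabla u$.
\end{abstract}

\maketitle
\tableofcontents

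\section{Introduction}

Let $(\Omega,\mu)$ be an $n$-dimensional probability space with Laplacian $L$, of one of the following two kinds:
\begin{itemize}
\item the \emph{periodic case}: $\Omega=(\R/2\pi\Z)^n$, $\mu$ is the normalized Lebesgue measure and $L=\Delta$;
\item the \emph{Gaussian case}: $\Omega=\R^n$, $\mu$ is the standard Gaussian measure $\gamma$ and $L=\Delta-x\cdot\nabla$.
\end{itemize}
We study the nonzero real functions $u\in\Dom(L)\subset L^2(\mu)$ such that, for some $M\ge1$,
\begin{equation}\label{e:eq}
|Lu|\le M|u|\qquad\text{almost everywhere.}
\end{equation}
These are the solutions of $Lu=Vu$ with $\|V\|_\infty\le M$. They include the eigenfunctions of Schr\"odinger operators with bounded potential on the torus and, up to the factor $e^{-|x|^2/4}$, those of bounded perturbations of the harmonic oscillator. Such a function is locally $C^{1,\alpha}$ for every $\alpha<1$. Its \emph{nodal set} and its \emph{singular set} are
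\[
Z(u):=\{u=0\},\qquad S(u):=\{u=|\nabla u|=0\}.
\]

Hardt and Simon \cite{HS} bounded the $(n-1)$-dimensional measure of $Z(u)$, and Naber and Valtorta \cite{NV} bounded the Minkowski contents of both sets. Their constants depend on $n$, as do those of all the later refinements that we know. It is natural to ask whether this dependence can be removed, since in many-body problems $n$ is proportional to the number of particles, and on Wiener space it is infinite. For the zero sets of polynomials this was done by Kane \cite{Kane}. To our knowledge the question has been open for solutions of \eqref{e:eq}. We answer it as follows, writing $\Bbf_r(A)$ for the $r$-neighborhood of a set $A$.

\begin{theorem}\label{t:main}
There is an absolute constant $C_0$ such that the following holds with $C_M:=\exp(C_0M^{20})$. If $n<\infty$ and $u\neq0$ satisfies \eqref{e:eq}, then for every $r>0$
\begin{equation}\label{e:tubes}
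\mu(\Bbf_r(Z(u)))\le C_M\,r,\qquad \mu(\Bbf_r(S(u)))\le C_M\,r^2 .
\end{equation}
In particular
\begin{equation}\label{e:hausdorff}
\int_{Z(u)}\frac{d\mu}{dx}\,d\mathcal H^{n-1}\le C_M,\qquad \int_{S(u)}\frac{d\mu}{dx}\,d\mathcal H^{n-2}\le C_M .
\end{equation}
\end{theorem}

The powers of $r$ are optimal. For $u=\sin x_1\cdots\sin x_d$ in the periodic case, and $u=x_1\cdots x_d$ in the Gaussian case, we have $M=d$ and the two integrals in \eqref{e:hausdorff} are of order $d$ and $d^2$. So the bound of order $\sqrt M$, which holds for nodal sets of Laplace eigenfunctions on a fixed analytic manifold \cite{DF}, cannot be uniform in $n$.

Both spaces make sense for $n=\infty$. Then $\mu$ is an infinite product measure, $|\nabla u|^2=\sum_i(\partial_iu)^2$, and $L$ is the closure of its restriction to the trigonometric (resp.\ algebraic) polynomials in finitely many variables. In the Gaussian case this is the abstract Wiener space. Solutions need no longer be continuous, so we replace $Z(u)$ and $S(u)$ by effective versions, defined through the semigroup $P_t:=e^{tL}$.

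\begin{theorem}\label{t:effective}
Let $n\le\infty$ and let $u\ne0$ satisfy \eqref{e:eq}. Then for every $t>0$
\begin{align*}
\mu\big(\big\{|u|\le\tfrac1{10}(P_tu^2)^{1/2}\big\}\big)&\le C_M\sqrt t,\\
\mu\big(\big\{|u|+\sqrt t\,|\nabla u|\le\tfrac1{10}(P_tu^2)^{1/2}\big\}\big)&\le C_M\,t .
\end{align*}
\end{theorem}

Recall that the perimeter of $U\subset\Omega$ is the supremum of $\int_U\operatorname{div}_\mu\Phi\,d\mu$ over the smooth cylindrical vector fields with $|\Phi|\le1$, where $-\operatorname{div}_\mu$ is the adjoint of $\nabla$.

\begin{theorem}\label{t:perimeter}
Let $n\le\infty$, let $u\neq0$ satisfy \eqref{e:eq} and set $U:=\{u>0\}$. Then
\begin{equation}\label{e:noise}
\int_U(1-P_t\mathbf 1_U)\,d\mu\le C_M\sqrt t\qquad\forall t>0,
\end{equation}
and $U$ has perimeter at most $C_M$.
\end{theorem}

In Wiener space even a convex set can have infinite perimeter \cite{CLMN}. The usual criteria for a \emph{given} sublevel set to have finite perimeter require integrability of $1/|\nabla u|$ or Sobolev regularity of $\nabla u/|\nabla u|$, see \cite{AM,CLMN}. Theorem \ref{t:perimeter} needs neither.

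The proof has three parts. First, the rescalings of $u$ around a point, seen as functions of a Gaussian direction, solve an ordinary differential equation in $L^2(\gamma)$. Outside a controlled set of scales they are close to elements of a Wiener chaos. Second, we restrict $u$ to a random slice of dimension $j=1$ for $Z(u)$ and $j=2$ for $S(u)$. A given nodal or singular point of the slice has, with probability at least $\frac12$, other such points at only a bounded number of dyadic distances. Third, a $j$-dimensional slice contains only boundedly many points with this property. All the geometry therefore takes place in dimension one or two.

We have not tried to optimize the exponent $20$, and we do not determine the true growth of $C_M$. The argument does not cover first order terms, variable leading coefficients, or solutions defined only locally.

\subsection{Comparison with the works of Naber--Valtorta and Kane}
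The singular set was shown to be countably $(n-2)$-rectifiable by Han \cite{Han}, and to have locally finite measure, for smooth coefficients, by Han, Hardt and Lin \cite{HHL}. Cheeger, Naber and Valtorta \cite{CNV} bounded the volume of its $r$-neighborhood by $Cr^{2-\eps}$. The loss was removed in \cite{NV}, with a constant of the form $C(n)^{\Lambda^2}$ for solutions of frequency $\Lambda$. Rougher coefficients are treated in \cite{HJ,JW}. For nodal sets of Laplace eigenfunctions, Logunov \cite{Log} proved a polynomial bound whose exponent depends on $n$; see \cite{Exp} for recent work on that exponent. In a fixed dimension these results cover more general equations than ours and depend more mildly on the frequency. They rely on elliptic estimates and on coverings or subdivisions of $\R^n$, neither of which is uniform in $n$.

We use several ideas from this literature. Our frequency function is the Gaussian one of Poon \cite{Poon}. The observation that a monotone quantity is pinched at all but boundedly many scales underlies \cite{CNV}. The control of the deviation from homogeneity by the frequency pinching, in a form which can be summed over scales, appears in \cite{DLMSV} and in \cite[Proposition 5.2]{DLSk}. Our Proposition \ref{p:pinching} is an estimate of this kind, and is the counterpart of the effective uniqueness of tangent maps in \cite{NV}.

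Slicing by random great circles is the method of Kane \cite{Kane}, who proved that the positivity set of a polynomial of degree $d$ has Gaussian surface area at most $d/\sqrt{2\pi}$. As noted in \cite{MR}, any bound for the number of zeros on a circle would serve. The restriction of a solution of \eqref{e:eq} to a circle is not analytic and solves no equation, so no such bound is at hand. Section \ref{s:slices} provides a substitute, which also works in codimension two.

\section{Preliminaries and main results}

We work throughout under the following assumption. Normalizing $u$ and rounding up $M$ only changes $C_0$.

\begin{assumption}\label{a:main}
$n\le\infty$, $M$ is a positive integer, and $u\in\Dom(L)$ satisfies \eqref{e:eq} and $\|u\|_2=1$. We fix a Borel representative of $u$, the continuous one if $n<\infty$.
\end{assumption}

The letters $C,c,C_1,C_2,\dots$ denote positive \emph{absolute} constants, and $r_0:=M^{-1/2}$.

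\subsection{The semigroup}
To a scale $r>0$ we attach $\tau:=\log r$ and the numbers
\[
(\rho,\sigma,t):=\begin{cases}\big(1,\ r,\ \tfrac12r^2\big)&\text{in the periodic case},\\[2pt]
\big((1+r^2)^{-1/2},\ r(1+r^2)^{-1/2},\ \tfrac12\log(1+r^2)\big)&\text{in the Gaussian case}.\end{cases}
\]
In both cases
\begin{equation}\label{e:mehler}
P_tf(x)=\int f(\rho x+\sigma\xi)\,d\gamma(\xi),\qquad \sigma=r\rho,\qquad\sigma^2\le2t\le r^2,\qquad\frac{dt}{d\tau}=\sigma^2 .
\end{equation}
The following facts hold in both cases and for every $n\le\infty$; see \cite{BGL}, and \cite{Wei} for the circle.
\begin{enumerate}[(S1)]
\item $\|P_tf\|_2\le e^{-t}\|f\|_2$ if $\int f\,d\mu=0$.
\item $\|P_tf\|_q\le\|f\|_2$ if $2\le q\le1+e^{2t}$.
\item $2t\,|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2$.
\item $\|\nabla^2f\|_2\le\|Lf\|_2$, with the Hilbert--Schmidt norm of the Hessian.
\end{enumerate}
If $n<\infty$, the kernel of $P_t$ with respect to $\mu$ is bounded in its second variable, locally uniformly in $t>0$.

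We write $\|\cdot\|$, with no subscript, for the norm of $L^2(\gamma)$ in the variable $\xi$. The operator $\Ncal:=-\Delta_\xi+\xi\cdot\nabla_\xi$ on this space has eigenvalues $k=0,1,2,\dots$. Its eigenspaces are the Wiener chaoses $\mathscr H_k$, and $\Pi_k$ is the projection onto $\mathscr H_k$. The inequality of Carbery and Wright \cite[Theorem 8]{CW} gives
\begin{equation}\label{e:CW}
\gamma(\{|h|\le\eps\})\le Ck\,\eps^{1/k}\qquad\text{for } h\in\mathscr H_k,\ \|h\|=1,\ k\ge1 .
\end{equation}

\subsection{Rescalings and the frequency function}
The rescalings of $u$ around $x$ are
\[
v(\tau)=v_x(\tau):=u(\rho x+\sigma\,\cdot\,),
\]
and a prime denotes the derivative in $\tau$.

\begin{lemma}\label{l:ode}
There is a set $\Omega_0$ of full measure, equal to $\Omega$ if $n<\infty$, such that for $x\in\Omega_0$ we have $v\in L^2_{\rm loc}(\R;\Dom\Ncal)\cap H^1_{\rm loc}(\R;L^2(\gamma))$ and
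\begin{equation}\label{e:ode}
v'=\Ncal v+F,\qquad\|F\|\le M\sigma^2\|v\| .
\end{equation}
\end{lemma}

We use the representative of $v$ which is continuous with values in $\Dom\Ncal^{1/2}$. Then
\begin{equation}\label{e:norms}
\|v\|^2=P_t(u^2)(x),\qquad\|\nabla v\|^2=\sigma^2P_t(|\nabla u|^2)(x).
\end{equation}
This holds for all $x$ and $r$ if $n<\infty$, and for each $r$ at almost every $x$ if $n=\infty$. The \emph{height}, the \emph{frequency} and the \emph{corrected frequency} are
\[
m(x,r):=\|v\|,\qquad N(x,r):=\frac{\|\nabla v\|^2}{\|v\|^2},\qquad\Ibf(x,r):=N(x,r)+M^2t^2 .
\]

\subsection{Subdivision and main estimate}
We have no bound for the frequency which is uniform in $x$, so we subdivide $\Omega$ into countably many pieces. Set
\[
G:=\big(u^2-1,\ |\nabla u|^2-\|\nabla u\|_2^2\big)
\]
and $T_0:=C_1M$, where the integer $C_1\ge6$ is fixed in Lemma \ref{l:tail}. Let $T(x)$ be the least integer $T\ge T_0$ such that $|P_TG(x)|\le\frac12$. Let $\Omega_*$ be the set of points of $\Omega_0$ at which $T(x)<\infty$ and \eqref{e:norms} holds for all integer $t$.

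\begin{proposition}\label{p:bound}
The set $\Omega_*$ has full measure, and equals $\Omega$ if $n<\infty$. For $x\in\Omega_*$ the height is positive on $]0,1]$, the function $\Ibf(x,\cdot)$ is continuous and nondecreasing there, and
\[
\Ibf(x,1)\le2M^2T(x)^2 .
\]
\end{proposition}

For $j\in\{1,2\}$ and $r\le r_0$ we introduce the high frequency sets
\[
\Sfrak_j(r):=\{x\in\Omega_*:\Ibf(x,r)>j-\tfrac12\}.
\]
The three theorems of the introduction will be deduced from the following one.

\begin{theorem}\label{t:quantitative}
Under Assumption \ref{a:main}, $\mu(\Sfrak_j(r))\le\exp(CM^{20})\,r^j$ for $j\in\{1,2\}$ and $r\in\,]0,r_0]$.
\end{theorem}

\section{Almost monotonicity and frequency bounds}\label{s:monotone}

\begin{lemma}\label{l:monotone}
Let $x\in\Omega_0$ and $\Wbf:=\|(\Ncal-N)v\|^2/\|v\|^2$. On any interval where $v\ne0$,
\begin{equation}\label{e:monotone}
\Ibf'\ge\Wbf\ge\tfrac12\dist(N,\Z),\qquad|(\log m)'-N|\le M\sigma^2\qquad\text{a.e.}
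\end{equation}
If $x\in\Omega_*$ and $0<s\le s'\le r_0$, then
\begin{equation}\label{e:growth}
e^{-1}\Big(\frac{s'}s\Big)^{\Ibf(x,s)}\le\frac{m(x,s')}{m(x,s)}\le e\Big(\frac{s'}s\Big)^{\Ibf(x,s')} .
\end{equation}
\end{lemma}

We also need to know that $T(x)$ is rarely large, even along a whole random slice. Fix $j\in\{1,2\}$ and take independent random points $X_0\sim\mu$ and $X_1,\dots,X_j\sim\gamma$. We define
\begin{itemize}
\item in the periodic case, $X_\omega:=X_0+\sum_{i=1}^j\omega_iX_i$ for $\omega\in\R^j$, and $\Sigma:=\{|\omega|\le1\}$;
\item in the Gaussian case, $X_\omega:=\sum_{i=0}^j\omega_iX_i$ for $\omega\in\Sigma:=\mathbb S^j$.
\end{itemize}
For each fixed $a\in\Sigma$ the point $X_a$ has law $\mu$. The derivatives $Y_1,\dots,Y_j$ of $\omega\mapsto X_\omega$ along an orthonormal basis at $a$ have law $\gamma$, and $X_a,Y_1,\dots,Y_j$ are independent.

\begin{lemma}\label{l:tail}
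We have $\|G\|_2\le e^{5M}$. If $C_1$ is large enough, then for every $T\ge T_0$
\[
\PP\Big(\esssup_{\omega\in\Sigma}|P_TG(X_\omega)|>\tfrac12\Big)\le\exp(-e^{T/2}).
\]
\end{lemma}

\subsection{Proof of Lemma \ref{l:ode}}
Suppose first that $u$ is any (trigonometric or algebraic) polynomial in finitely many variables, and let $z=\rho x+\sigma\xi$. The chain rule gives $v'=\xi\cdot\nabla_\xi v$ in the periodic case and $v'=\xi\cdot\nabla_\xi v-\sigma^2z\cdot\nabla u(z)$ in the Gaussian case. Since $\Delta_\xi v=\sigma^2\Delta u(z)$, in both cases
\[
v'=\Ncal v+F,\qquad F:=\sigma^2(Lu)(\rho x+\sigma\,\cdot\,).
\]
Moreover $\|\Ncal v\|^2=\|\nabla v\|^2+\|\nabla^2v\|^2$. For a compact interval $J$ we thus have
\[
\int_J\big(\|v\|^2+\|\Ncal v\|^2+\|v'\|^2\big)\,d\tau\le C(J)\int_JP_t\big(u^2+|\nabla u|^2+|\nabla^2u|^2+|Lu|^2\big)(x)\,d\tau .
\]
Now approximate the given $u$ by polynomials $u_l$, with summable errors in the graph norm of $L$. By (S4), the right hand side evaluated on $u-u_l$ tends to $0$ for almost every $x$. If $n<\infty$ it does so for every $x$, because the kernel is bounded. Passing to the limit and using \eqref{e:eq} proves the lemma, and also \eqref{e:norms}. \qed

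\subsection{Proof of Lemma \ref{l:tail}}
Write $Lu=Vu$ with $|V|\le M$. Then $u=e^{t(L-V)}u$, and the Trotter formula gives
\begin{equation}\label{e:kato}
|u|\le e^{Mt}P_t|u| .
\end{equation}
By (S2), $\|u\|_4\le e^M$. Applying (S3) to $u=P_1u-\int_0^1P_sLu\,ds$ yields $\|\nabla u\|_4\le3Me^M$. Hence $\|G\|_2\le10M^2e^{2M}\le e^{5M}$.

Let $q:=e^{T/2}\ge4$ and let $f$ be a component of $P_TG$. We use the embedding $W^{1,4}(\Sigma)\subset L^\infty(\Sigma)$, Jensen's inequality, and the independence of $X_a$ and the $Y_i$. They give
\[
\Big(\EE\esssup_{\omega\in\Sigma}|f(X_\omega)|^q\Big)^{1/q}\le C\big(\|f\|_q+\sqrt q\,\|\nabla f\|_q\big),
\]
where for $n=\infty$ we first condition $f$ on finitely many coordinates. By (S3), (S2) and (S1),
\[
\|f\|_q+\|\nabla f\|_q\le C\|P_{T-1}G\|_q\le C\|P_{3T/4-1}G\|_2\le Ce^{5M-3T/4}.
\]
So the essential supremum in the statement has $L^q$ norm at most $Ce^{5M-T/2}$. This is at most $\frac1{2e}$ if $C_1$ is large, and Markov's inequality bounds the probability by $e^{-q}$. \qed

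\subsection{Proof of Lemma \ref{l:monotone} and of Proposition \ref{p:bound}}
By Lemma \ref{l:ode}, the functions $\|v\|^2$ and $\|\nabla v\|^2$ are locally absolutely continuous, with derivatives $2\langle v,v'\rangle$ and $2\langle\Ncal v,v'\rangle$. This gives the estimate for $(\log m)'$, and also
\[
N'=2\Wbf+\frac{2\langle(\Ncal-N)v,F\rangle}{\|v\|^2}\ge\Wbf-M^2\sigma^4 .
\]
Since $(t^2)'=2t\sigma^2\ge\sigma^4$, we obtain $\Ibf'\ge\Wbf$. Next, $N$ and $\Wbf$ are the mean and the variance of the probability distribution $\|\Pi_kv\|^2/\|v\|^2$ on the integers. If $l\le N\le l+1$ with $l\in\Z$, averaging the inequality $(k-l)(k-l-1)\ge0$ gives $\Wbf\ge(N-l)(l+1-N)$. This proves \eqref{e:monotone}.

By (S1), $P_TG\to0$ almost everywhere along the integers, and everywhere if $n<\infty$. This proves the first claim of the proposition. Let $x\in\Omega_*$ and $T=T(x)$. Since $\|\nabla u\|_2^2\le M$, at the scale with $t=T$ we have $m^2\ge\frac12$ and $N\le2\sigma^2(M+\frac12)\le6MT$. Hence $\Ibf\le2M^2T^2$ at that scale, which is larger than $1$. By \eqref{e:monotone} the same bound persists at smaller scales as long as $v\neq0$. Then $(\log m)'$ is bounded above, so $v$ cannot vanish at a smaller scale. The proposition follows.

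Finally, for $r\le r_0$ we have $|(\log m)'-\Ibf|\le Mr^2+\frac14M^2r^4$. The integral of the right hand side over $\tau\le\log r_0$ is less than $1$, which gives \eqref{e:growth}. \qed

\section{Frequency pinching}

We now show that the rescalings are almost homogeneous outside a set of scales of controlled size. This size must be logarithmic in the accuracy $\delta$, since it will later be exponentiated.

\begin{proposition}\label{p:pinching}
Let $x\in\Omega_*$, let $\Lambda\ge M$ be an integer with $\Ibf(x,1)\le\Lambda$, and let $0<\delta\le10^{-3}$. Define $\tau_\delta$ by $e^{\tau_\delta}=\delta^{1/4}r_0$. There are disjoint closed intervals $J_0,\dots,J_\Lambda\subset\,]-\infty,\tau_\delta]$, possibly empty or unbounded, with the following properties.
\begin{enumerate}[(a)]
\item The set $\mathscr T:=\,]-\infty,0]\setminus\bigcup_kJ_k$ has measure at most $C\Lambda\log\frac1\delta$.
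\item If $J_k\ne\emptyset$, there are $\lambda_k>0$ and $h_k\in\mathscr H_k$ with $\|h_k\|=1$ such that $w_k(\tau):=\lambda_k^{-1}e^{-k\tau}v(\tau)$ satisfies $\frac12\le\|w_k\|\le2$ on $J_k$ and
\begin{equation}\label{e:pinching}
\int\esssup_{\tau\in J_k}|w_k(\tau)(\xi)-h_k(\xi)|^2\,d\gamma(\xi)\le C\delta .
\end{equation}
\end{enumerate}
Moreover $\lim_{r\downarrow0}\Ibf(x,r)$ is an integer.
\end{proposition}

\subsection{Proof of Proposition \ref{p:pinching}}
For $\tau\le\tau_\delta$ we have $0\le\Ibf-N\le\delta/4$. Let
\[
J_k:=\{\tau\le\tau_\delta:|\Ibf-k|\le\delta\}.
\]
On the rest of $]-\infty,\tau_\delta]$ we have $\dist(\Ibf,\Z)>\delta$, so \eqref{e:monotone} gives $\Ibf'\ge\frac14\dist(\Ibf,\Z)$. Changing variables from $\tau$ to $\Ibf\in[0,\Lambda]$, we see that this set has measure at most $8\Lambda\log\frac1\delta$. As $\delta$ is arbitrary, the limit of $\Ibf$ is an integer. We now replace each $J_k$ of length less than $1$ by the empty set. Since $|\tau_\delta|\le\Lambda\log\frac1\delta$, (a) follows.

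Fix a remaining interval $J_k$. On it $|N-k|=\dist(N,\Z)\le2\Wbf$ and $|N-k|\le2\delta$, so $(N-k)^2\le\Wbf$. Since $\int_{J_k}\Wbf\le2\delta$, we obtain
\begin{equation}\label{e:pinch2}
\int_{J_k}|N-k|\,d\tau\le4\delta,\qquad\int_{J_k}\frac{\|(\Ncal-k)v\|^2}{\|v\|^2}\,d\tau\le4\delta .
\end{equation}
Choose $\tau_k\in J_k$ at which the second integrand is at most $4\delta$. Choose $\lambda_k$ so that $h_k:=\Pi_kw_k(\tau_k)$ has norm $1$. Put $z:=w_k-\Pi_kw_k$ and note that $\|z\|\le\|(\Ncal-k)w_k\|$. By \eqref{e:monotone} and \eqref{e:pinch2}, the oscillation of $\log\|w_k\|$ on $J_k$ is at most $4\delta+\sqrt\delta$. Hence $\frac12\le\|w_k\|\le2$.

By \eqref{e:ode}, $w_k'=(\Ncal-k)w_k+\tilde F$ with $\|\tilde F\|\le2Me^{2\tau}$. Thus $\int_{J_k}\|\tilde F\|\le\sqrt\delta$ and $\int_{J_k}\|\tilde F\|^2\le\delta$. For almost every $\xi$ we have
\[
\sup_{J_k}|\Pi_kw_k-h_k|\le\int_{J_k}|\Pi_k\tilde F|\,d\tau,\qquad \sup_{J_k}z^2\le z(\tau_k)^2+\int_{J_k}\big(z^2+(z')^2\big)\,d\tau .
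\]
The first right hand side has $L^2(\gamma)$ norm at most $\sqrt\delta$. The second has $\gamma$-integral at most $C\delta$, by \eqref{e:pinch2} and the bound $\|z'\|\le\|(\Ncal-k)w_k\|+\|\tilde F\|$. This proves \eqref{e:pinching}. \qed

\section{Wiener chaoses on random circles}

In a fixed dimension, the codimension of the singular set comes from the fact that a homogeneous harmonic polynomial of one variable has degree at most one. The next proposition takes the place of this fact. It says that an element of a Wiener chaos has only simple zeros on most circles, quantitatively and uniformly in $n$.

\begin{proposition}\label{p:circle}
Let $k\ge1$, $h\in\mathscr H_k$ and $\|h\|=1$. Let $Y_1,Y_2\sim\gamma$ be independent, and consider the random trigonometric polynomial $p(\varphi):=h(Y_1\cos\varphi+Y_2\sin\varphi)$, which has degree at most $k$. Then for $0<\eps<1$
\[
\PP\big(\exists\varphi_0:\ |p(\varphi_0)|\le\eps\ \text{ and }\ |\dot p(\varphi_0)|\le\eps\big)\le C^k\eps^{1/(3k)} ,
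\]
where the dot denotes the derivative in $\varphi$.
\end{proposition}

For $j\in\{1,2\}$ and $\theta\in\mathbb S^{j-1}$ we write $Y_\theta:=\sum_i\theta_iY_i$. We give $\mathbb S^{j-1}$ its uniform probability measure, and set $\dot p:=0$ when $j=1$.

\begin{corollary}\label{c:circle}
Let $\Lambda\ge1$ and $K:=\exp(C_2\Lambda^2)$, with $C_2$ sufficiently large. If $0\le k\le\Lambda$, $h\in\mathscr H_k$ and $\|h\|=1$, then with probability at least $1-\frac1{20(\Lambda+1)}$ the function $p(\theta):=h(Y_\theta)$ satisfies
\begin{equation}\label{e:nondeg}
|p|\le K\quad\text{and}\quad|p|+|\dot p|\ge K^{-1}\quad\text{on }\mathbb S^{j-1},\qquad\|p\|_{L^2(\mathbb S^{j-1})}\ge K^{-2}.
\end{equation}
\end{corollary}

\begin{proof}
The case $k=0$ is trivial. The first bound follows from Markov's inequality, since $\max p^2\le(2k+1)\|p\|_{L^2}^2$ and $\EE\|p\|^2_{L^2}=1$. The second follows from \eqref{e:CW} if $j=1$ and from Proposition \ref{p:circle} if $j=2$. It implies the third because $\|\dot p\|_{L^2}\le\Lambda\|p\|_{L^2}$.
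\end{proof}

\subsection{Proof of Proposition \ref{p:circle}}
By approximation we may assume that $h$ depends on finitely many variables. Let $q:=p-i\eps$, and let $\av$ denote the average in $\varphi$.

\medskip
\emph{Step 1: An integral identity.} For each $\varphi$, the point $Y_1\cos\varphi+Y_2\sin\varphi$ and its derivative are independent with law $\gamma$. Integrating by parts and using $\Ncal h=kh$, we find
\begin{equation}\label{e:ibp}
\EE\Real\av\Big(\frac{\dot q}q\Big)^2=\Real\int\frac{|\nabla h|^2}{(h-i\eps)^2}\,d\gamma=-k\Real\int\frac h{h-i\eps}\,d\gamma\le0 .
\end{equation}
Write $q(\varphi)=z^{-k}Q(z)$, where $z=e^{i\varphi}$ and $Q$ is a polynomial of degree at most $2k$. Since $q$ has constant nonzero imaginary part, its winding number is zero. So $Q$ has $k$ zeros in the open unit disc, none on the circle, and $k'\le k$ outside. Summing over the zeros with multiplicity,
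\[
\frac{\dot q}q=i(\alpha-\beta),\qquad\alpha:=\sum_{|\zeta|<1}\frac\zeta{z-\zeta},\qquad\beta:=\sum_{|\zeta|>1}\frac z{\zeta-z}.
\]
Let $A_-$ and $A_+$ be the sums of the Poisson kernels $\big|1-|\zeta|^2\big|/|z-\zeta|^2$ over the inner and the outer zeros respectively. Then $2\Real\alpha=A_--k$ and $2\Real\beta=A_+-k'$. The function $\alpha$ has only negative Fourier modes, and $\beta$ only positive ones. Therefore
\[
\Real\av(\dot q/q)^2=2\Real\av(\alpha\beta)=4\av(\Real\alpha\,\Real\beta)=\av(A_-A_+)-kk' .
\]
Together with \eqref{e:ibp} this gives
\begin{equation}\label{e:AA}
\EE\av(A_-A_+)\le k^2 .
\end{equation}

\medskip
\emph{Step 2: Almost double zeros.} Put $s_0:=\eps^{1/(3k)}$. We may assume that $4(k+2)16^ks_0\le1$, since otherwise the claim is trivial. Suppose that $\varphi_0$ is as in the statement. Let $z_0:=e^{i\varphi_0}$, and let $s$ be the distance from $z_0$ to the nearest zero $\zeta$ of $Q$. Factorizing $Q$ gives
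\begin{equation}\label{e:Q}
|Q(z)|\le2\eps\,(1+|z-z_0|/s)^{2k}\qquad\forall z\in\mathbb C .
\end{equation}
If $s>s_0$, then $|h(Y_1)|\le|Q(1)|\le2\eps(3/s_0)^{2k}$. By \eqref{e:CW} this has probability at most $Cks_0$.

Suppose now that $s\le s_0$. By \eqref{e:Q} and Cauchy's estimate, the derivative of $Q$ is bounded by $2\eps16^k/s$ on the disc of radius $2s$ around $z_0$. This disc contains $\zeta$ and $\zeta/|\zeta|$, and $|Q|\ge\eps$ at the latter point. Hence $\big|1-|\zeta|\big|\ge s/(2\cdot16^k)$. It follows that one of $A_\pm(\varphi_0)$ is at least
\[
b:=(2\cdot16^ks)^{-1}\ge2(k+2).
\]
On the other hand $|\dot q/q|\le1$ at $\varphi_0$. Taking imaginary parts, we get $|A_--A_+|\le k+2$ there. So both $A_\pm(\varphi_0)$ are at least $b/2$.

For $|\varphi-\varphi_0|\le s$, the distance from $e^{i\varphi}$ to each zero is at most twice that from $z_0$. Thus $A_\pm\ge b/8$ on this arc, and
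\[
\av(A_-A_+)\ge c\,sb^2\ge C^{-k}s_0^{-1}.
\]
By \eqref{e:AA} this has probability at most $C^kk^2s_0$. \qed

\section{Separation on random slices}\label{s:slices}

Fix $j\in\{1,2\}$, $r\in\,]0,r_0]$ and an integer $\Lambda\ge M$, and let $K$ be as in Corollary \ref{c:circle}. We study the restriction $g(\omega):=u(X_\omega)$ of $u$ to the slice of Section \ref{s:monotone}. Almost surely it is locally square integrable.

Around $a\in\Sigma$ we use polar coordinates $R>0$, $\theta\in\mathbb S^{j-1}$, where $\theta$ is identified with a unit tangent vector at $a$. They are given by $\omega_a(R,\theta):=a+R\theta$ in the periodic case and by $\omega_a(R,\theta):=(a+R\theta)/\sqrt{1+R^2}$ in the Gaussian case. In both cases
\begin{equation}\label{e:slice}
g(\omega_a(e^\tau,\theta))=v_{X_a}(\tau)(Y_\theta).
\end{equation}
Thus the slice consists exactly of the rescalings around $X_a$, evaluated at random directions. Let $\mathcal B_a(s)$ be the ball $\{R<s\}$ around $a$, and set
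\[
[g]_{a,s}:=\Big(s^{-j}\int_{\mathcal B_a(s)}g^2\Big)^{1/2}.
\]
Finally, let $K_1:=\exp(C_3\Lambda^4)$ and $\ell:=C_4\Lambda^5$. The constant $C_3$ and the integer $C_4$ will be chosen below, in this order, and with $K_1\ge K^4$.

\begin{definition}\label{d:good}
We denote by $\mathscr V(g)$ the set of points $a\in\Sigma$ such that
\begin{equation}\label{e:V}
[g]_{a,s}\le K_1(s/s')^{j-1/2}[g]_{a,s'}\qquad\text{whenever } r\le s\le s'\le r_0 .
\end{equation}
We denote by $\mathscr A(g)$ the set of points $a\in\mathscr V(g)$ for which the distances $\dist(a,b)\ge r$, with $b\in\mathscr V(g)$, lie in at most $\ell$ of the dyadic intervals $[2^i,2^{i+1}[$.
\end{definition}

Condition \eqref{e:V} is closed in $(a,g)\in\Sigma\times L^2_{\rm loc}$, and $\Sigma$ is compact. Hence $\{(a,g):a\in\mathscr A(g)\}$ is a Borel set. The next two statements say that $\mathscr A(g)$ is always small, but is likely to contain any given point of high frequency.

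\begin{lemma}\label{l:count}
For every $g$ we have $\mathcal H^j(\mathscr A(g))\le C^{\ell+1}r^j$.
\end{lemma}

\begin{proposition}\label{p:good}
Let $a\in\Sigma$, and let $x\in\Sfrak_j(r)$ satisfy $\Ibf(x,1)\le\Lambda$. Conditionally on $X_a=x$, we have $a\in\mathscr A(g)$ with probability at least $\frac12$.
\end{proposition}

\subsection{Proof of Lemma \ref{l:count}}
Let $A\subset\Sigma$ be a finite set such that, for each $a\in A$, the distances from $a$ to the other points of $A$ lie in at most $l$ dyadic intervals. We claim that $\#A\le C^l$. This is clear for $l=0$.

Let $l\ge1$ and let $d>0$ be the diameter of $A$. Since $j\le2$, we can split $A$ into $C$ pieces of diameter less than $d/4$. Each $a\in A$ is at distance at least $d/2$ from some point of $A$. The dyadic interval containing that distance contains no distance within the piece of $a$. Each piece therefore satisfies the hypothesis with $l-1$, and the claim follows by induction.

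Applying the claim to a maximal $r$-separated subset of $\mathscr A(g)$ proves the lemma. \qed

\subsection{Proof of Proposition \ref{p:good}}
Only $Y_1,\dots,Y_j$ are random now, and we write $m(s)=m(x,s)$. Given $\eps\le K^{-3}$, apply Proposition \ref{p:pinching} with $\delta=\eps^3$. Denote the resulting set $\mathscr T$ by $\mathscr T_\eps$, and put $p_k(\theta):=h_k(Y_\theta)$. Let $\mathscr G_\eps$ be the event that, for every $k$ with $J_k\neq\emptyset$, the function $p_k$ satisfies \eqref{e:nondeg} and
\begin{equation}\label{e:close}
\|w_k(\tau)(Y_\cdot)-p_k\|_{L^2(\mathbb S^{j-1})}\le\eps\qquad\text{for a.e. }\tau\in J_k .
\end{equation}
Each $Y_\theta$ has law $\gamma$. So Corollary \ref{c:circle}, \eqref{e:pinching} and Markov's inequality give
\[
\PP(\mathscr G_\eps)\ge1-\tfrac1{20}-C(\Lambda+1)\eps\ge\tfrac9{10}.
\]
We will use this for two different values of $\eps$.

\medskip
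\emph{Step 1: The point $a$ belongs to $\mathscr V(g)$.} Take $\eps=K^{-3}$ and let $B:=|\mathscr T_\eps|+1\le C\Lambda^3$. Consider
\[
\Gamma(\tau):=\frac{\|v(\tau)(Y_\cdot)\|_{L^2(\mathbb S^{j-1})}}{\|v(\tau)\|},
\]
which satisfies $\EE\,\Gamma(\tau)^2=1$. With probability at least $\frac8{10}$, the event $\mathscr G_\eps$ occurs and $\int_{\mathscr T_\eps}\Gamma^2\le10B$. Assume that this is the case. By \eqref{e:nondeg} and \eqref{e:close}, we have $K^{-3}\le\Gamma\le4K$ almost everywhere on $]-\infty,0]\setminus\mathscr T_\eps$.

Let $s\le r_0$. By \eqref{e:slice}, $[g]_{a,s}^2$ is comparable, up to absolute constants, to
\[
\int_{-\infty}^{\log s}\Gamma(\tau)^2\,m(e^\tau)^2\,(e^\tau/s)^j\,d\tau .
\]
By \eqref{e:growth} this integral is at most $C(K^2+B)\,m(s)^2$. For a lower bound, note that $[\log s-B,\log s]\setminus\mathscr T_\eps$ has measure at least $1$. On that set $m(e^\tau)\ge e^{-1-\Lambda B}m(s)$, again by \eqref{e:growth}. Altogether,
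\[
e^{-C\Lambda^4}m(s)\le[g]_{a,s}\le e^{C\Lambda^4}m(s)\qquad\forall s\in\,]0,r_0].
\]
Since $x\in\Sfrak_j(r)$, \eqref{e:growth} also gives $m(s)\le e(s/s')^{j-1/2}m(s')$ for $r\le s\le s'\le r_0$. Hence $a\in\mathscr V(g)$ if $C_3$ is large enough. This fixes $K_1$.

\medskip
\emph{Step 2: The pinched annuli do not meet $\mathscr V(g)$.} Now take $\kappa:=K_1^{-4}$ and $\eps:=\kappa^3$, and assume that $\mathscr G_\eps$ occurs. Let $b=\omega_a(R,\theta_0)\in\Sigma$, where
\begin{equation}\label{e:annulus}
R\ge r/\kappa\qquad\text{and}\qquad[\log(R/4),\log(4R)]\subset J_k\ \text{ for some }k .
\end{equation}
We claim that $b\notin\mathscr V(g)$. Note that $4R\le\eps^{3/4}r_0$. In particular the annulus $\mathcal R:=\{R/4\le e^\tau\le4R\}$ around $a$ contains $\mathcal B_b(R/2)$. On $\mathcal R$ we compare
\[
\tilde g:=\frac g{\lambda_kR^k}=\Big(\frac{e^\tau}R\Big)^kw_k(\tau)(Y_\theta)\qquad\text{with}\qquad f:=\Big(\frac{e^\tau}R\Big)^kp_k(\theta).
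\]
We use \eqref{e:close}, \eqref{e:nondeg} and Bernstein's inequality for $p_k$, and we absorb factors $C^\Lambda$ into $K$. This gives
\[
R^{-j}\int_{\mathcal R}|\tilde g-f|^2\le K^2\eps^2,\qquad|f|+R|\nabla f|+R^2|\nabla^2f|\le K^2\ \text{ on }\mathcal R .
\]
In particular $[\tilde g]_{b,R/2}\le CK^2$.

By \eqref{e:nondeg}, we have $|f(b)|\ge K^{-1}$ if $j=1$, and $|f(b)|+R|\nabla f(b)|\ge K^{-1}$ if $j=2$. We compare $f$ with its Taylor polynomial of degree $j-1$ at $b$, and recall that $\kappa\le K^{-16}$. We obtain
\[
[\tilde g]_{b,\kappa R}\ge cK^{-1}\kappa^{j-1}-CK^2\kappa^j-K\eps\kappa^{-j/2}\ge\tfrac c2K^{-1}\kappa^{j-1}.
\]
If $b$ belonged to $\mathscr V(g)$, then \eqref{e:V} with $s=\kappa R$ and $s'=R/2$ would give
\[
[\tilde g]_{b,\kappa R}\le CK_1K^2\kappa^{j-1/2}=CK_1^{-1}K^2\kappa^{j-1}.
\]
The two bounds imply $K_1\le CK^3$. This contradicts $K_1\ge K^4$ when $C_2$ is large, and the claim follows.

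\medskip
\emph{Step 3: Counting the remaining scales.} The events of Steps 1 and 2 occur together with probability at least $\frac7{10}$. Suppose that they do, and let $b\in\mathscr V(g)$ with $\dist(a,b)\ge r$. Distances larger than $\frac1{10}$ occupy at most $C$ dyadic intervals. Otherwise $b=\omega_a(R,\theta_0)$ with $R/2\le\dist(a,b)\le R\le\frac14$, and \eqref{e:annulus} fails.

So either $R<r/\kappa$, or $\log R$ is within $\log4$ of the set $\mathscr T_\eps$ of Step 2. That set is a union of at most $\Lambda+2$ intervals, of total length at most $C\Lambda\log\frac1\eps\le C\Lambda^5$. Since $\log\frac1\kappa\le C\Lambda^4$, the distances in question occupy at most $C_4\Lambda^5$ dyadic intervals for a suitable $C_4$. Thus $a\in\mathscr A(g)$. \qed

\section{Volume of the high frequency sets}

\subsection{Proof of Theorem \ref{t:quantitative}}
Fix an integer $T\ge T_0$ and let $\Sfrak^T:=\{x\in\Sfrak_j(r):T(x)=T\}$. By Proposition \ref{p:bound}, we may apply Section \ref{s:slices} to the points of $\Sfrak^T$ with $\Lambda=2M^2T^2$. For every $a\in\Sigma$, Proposition \ref{p:good} gives
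\[
\tfrac12\,\mu(\Sfrak^T)\le\PP\big(a\in\mathscr A(g)\ \text{ and }\ T(X_a)=T\big).
\]
We integrate over $a\in\Sigma$ and use Fubini's theorem and Lemma \ref{l:count}. This yields
\[
\mu(\Sfrak^T)\le\exp\big(C(MT)^{10}\big)\,r^j\ \PP\big(\mathcal H^j(\{a\in\Sigma:T(X_a)=T\})>0\big).
\]
For $T=T_0=C_1M$ the right hand side is at most $\exp(CM^{20})r^j$. If $T>T_0$, then $T(X_a)=T$ implies $|P_{T-1}G(X_a)|>\frac12$. Lemma \ref{l:tail} and the inequality $M\le T$ then give
\[
\mu(\Sfrak^T)\le\exp\big(CT^{20}-e^{(T-1)/2}\big)\,r^j .
\]
The sum of these bounds over $T$ is at most $Cr^j$. \qed

\section{Minkowski content bounds}

In this section $n<\infty$, and we write $Z_1:=Z(u)$ and $Z_2:=S(u)$. To prove Theorem \ref{t:main} we must compare the heights at nearby points, with a constant independent of $n$.

\begin{lemma}\label{l:harnack}
If $\dist(x,y)\le s$ and $es\le r_0$, then $m(x,s)\le3\,m(y,es)$.
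\end{lemma}

\begin{proof}
Let $\tau=\log s$, and let $t<t'$ be the times attached to the scales $s$ and $es$. By \eqref{e:kato} and \eqref{e:mehler},
\[
|v_y(\tau)|\le e^{M(t'-t)}(P_{t'-t}|u|)(\rho y+\sigma\,\cdot\,)=e^{M(t'-t)}\,e^{-\Ncal}|v_y(\tau+1)| .
\]
Since $Mt'\le\frac12$, (S2) applied to $e^{-\Ncal}$ gives $\|v_y(\tau)\|_{L^4(\gamma)}\le e^{1/2}m(y,es)$. Next, $v_x(\tau)(\xi)=v_y(\tau)(\xi+\eta)$ with $\eta=(x-y)/s$ and $|\eta|\le1$. Therefore
\[
m(x,s)^2=\int v_y(\tau)^2\,e^{\eta\cdot\xi-|\eta|^2/2}\,d\gamma\le e^{1/2}\|v_y(\tau)\|_{L^4(\gamma)}^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Let $x\in Z_j$. The function $u$ is $C^{1,1/2}$ near $x$. At distance at least $1$ from $x$, the kernel of $P_t$ tends to $0$ uniformly, faster than any power of $t$. Hence $m(x,s)=O(s^{j-1/2})$ as $s\downarrow0$; the implicit constant is irrelevant here. By \eqref{e:growth}, the limit of $\Ibf(x,s)$ is at least $j-\frac12$. This limit is an integer by Proposition \ref{p:pinching}. So $\Ibf(x,\cdot)\ge j$.

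Let $A>1$ be a large absolute constant. Suppose that $\dist(x,y)\le s$ and $e^2As\le r_0$. If $y\notin\Sfrak_j(e^2As)$, then Lemma \ref{l:harnack} and \eqref{e:growth} give
\[
m(y,s)\le3\,m(x,es)\le CA^{-j}m(x,eAs)\le CA^{-j}m(y,e^2As)\le CA^{-1/2}m(y,s),
\]
which is false for large $A$. Thus $\Bbf_s(Z_j)\subset\Sfrak_j(Cs)$ for $s\le r_0/C$, and \eqref{e:tubes} follows from Theorem \ref{t:quantitative}. For larger $s$ the estimate is trivial, since $\mu$ is a probability measure.

The set $S(u)$ is countably $(n-2)$-rectifiable by \cite{Han}, and $Z(u)\setminus S(u)$ is a $C^1$ hypersurface. The lower Minkowski content of a closed countably $\mathcal H^k$-rectifiable set is at least its $\mathcal H^k$ measure \cite[Proposition 2.101]{AFP}. We apply this to finitely many disjoint compact subsets of $Z_j$, on each of which $d\mu/dx$ is almost constant. It follows that the two integrals in \eqref{e:hausdorff} are at most
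\[
\liminf_{s\downarrow0}\frac{\mu(\Bbf_s(Z_1))}{2s}\qquad\text{and}\qquad\liminf_{s\downarrow0}\frac{\mu(\Bbf_s(Z_2))}{\pi s^2}
\]
respectively. This proves \eqref{e:hausdorff}. \qed

\section{Effective estimates and perimeter}

We return to the case $n\le\infty$ and set $r_1:=r_0/10$. The estimates of Theorem \ref{t:effective} and \eqref{e:noise} are trivial when $t\ge c/M$. We may therefore assume that the scale $r$ attached to $t$ satisfies $r\le r_1$. Then $r\le2\sqrt t$.

\subsection{Proof of Theorem \ref{t:effective}}
Let $x\in\Omega_*$ and $i\in\{0,1\}$. By \eqref{e:ode}, $(e^{-i\tau}\Pi_iv)'=e^{-i\tau}\Pi_iF$. By \eqref{e:growth}, $\|F(\tau)\|\le eMe^{2\tau}m(x,r)$ for $\tau\le\log r$. So $e^{-i\tau}\Pi_iv$ has a limit $c_i$ as $\tau\to-\infty$, and
\begin{equation}\label{e:jet}
\|\Pi_iv(\log r)-r^ic_i\|\le eMr^2\,m(x,r)\le\tfrac1{30}\,m(x,r).
\end{equation}
We have $\Pi_0v=P_tu(x)$ and $\Pi_1v=\sigma\,P_t(\nabla u)(x)\cdot\xi$. Hence $c_0=u(x)$ and $\|c_1\|=|\nabla u(x)|$ for almost every $x$.

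If such a point is not in $\Sfrak_j(r)$, then $N(x,r)\le j-\frac12$. This forces $\sum_{i<j}\|\Pi_iv\|^2\ge m^2/(2j)$ at the scale $r$. By \eqref{e:jet},
\begin{equation}\label{e:lower}
\sum_{i<j}r^i|\nabla^iu(x)|\ge\tfrac14\,m(x,r)>0 .
\end{equation}
In view of \eqref{e:norms}, the two sets in the theorem are contained in $\Sfrak_1(r)$ and $\Sfrak_2(r)$ respectively, up to null sets. Theorem \ref{t:quantitative} concludes the proof. \qed

\subsection{Proof of Theorem \ref{t:perimeter}}
Let $r\le s\le r_1$ and consider almost any $x\notin\Sfrak_1(s)$. By \eqref{e:lower}, $0<m(x,s)\le4|u(x)|$. The function $z:=v-\Pi_0v$ satisfies $\|z\|'\ge\|z\|-\|F\|$ by \eqref{e:ode}. Integrating between the scales $r$ and $s$ gives $\|z(\log r)\|\le2(r/s)\,m(x,s)$. Adding \eqref{e:jet} with $i=0$, we get
\[
\|v(\log r)-u(x)\|\le C\,\frac rs\,|u(x)| .
\]
By Chebyshev's inequality, $1-P_t\mathbf 1_U(x)\le C(r/s)^2$ if moreover $x\in U$. We use this for $s=2^lr$ and sum over the differences of the increasing sets $\Sfrak_1(2^lr)$. The result is
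\[
\int_U(1-P_t\mathbf 1_U)\,d\mu\le C\sum_{l\ge0:\ 2^lr\le r_1}4^{-l}\mu(\Sfrak_1(2^lr))+C\Big(\frac r{r_1}\Big)^2\le\exp(CM^{20})\,r ,
\]
which is \eqref{e:noise}.

The passage from \eqref{e:noise} to the perimeter is a known semigroup argument, cf.\ \cite{Led,Nee}. Let $f:=P_t\mathbf 1_U$ and $\chi_t:=3f^2-2f^3$. By (S3), $|\nabla\chi_t|\le3f(1-f)/\sqrt{2t}$. By the symmetry of $P_t$,
\[
\int f(1-f)\,d\mu=\int_U(1-P_{2t}\mathbf 1_U)\,d\mu .
\]
Hence $\int|\nabla\chi_t|\,d\mu\le\exp(CM^{20})$ for all $t$. As $t\downarrow0$ we have $\chi_t\to\mathbf 1_U$ in $L^2(\mu)$, so the same bound holds for the perimeter of $U$. \qed

\end{document}
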